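\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Sens}{\mathrm{Sens}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\wt}{\widetilde}
\newcommand{\shrink}{\textsc{Shrink}}
\newcommand{\visit}{\textsc{Visit}}
\newcommand{\evaluate}{\textsc{Evaluate}}
\newcommand{\findterm}{\textsc{Find-Term}}
\newcommand{\testdnf}{\textsc{Test-DNF}}
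\newcommand{\algbox}[1]{\begin{center}\fbox{\parbox{0.93\textwidth}{#1}}\end{center}}

\title{Distribution-Free DNF Testing via Locally Mixing Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many queries are needed to test whether a function $f:\zo^n\to\zo$ is an $s$-term DNF formula, when distance is measured under an arbitrary and unknown distribution. To our knowledge, nothing substantially better than the $O(sn/\eps)$ bound that comes from learning was known for any $s\ge2$.
\begin{itemize}
\item[(1)] We give a tester that makes $\poly(s/\eps)\cdot\wt O(n^{1/3})$ queries, and we show that the exponent $1/3$ is optimal. For small constant $\eps$ and $s\le\polylog(n)$, the query complexity is therefore $\wt\Theta(n^{1/3})$.
\item[(2)] We show that this saving disappears for large formulas. For $n\le s\le\poly(n)$ the query complexity is $\wt\Theta(sn)$, so testing is as hard as learning.
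\end{itemize}
Result (1) rests on a version of the locally mixing random walks of Alman, Nadimpalli, Patel and Servedio in which the number of steps does not depend on $n$. From any satisfying assignment, the walk has a constant probability of reaching a point around which $f$ looks like a single term in all the directions that the tester examines.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

An \emph{$s$-term DNF formula} is a disjunction of at most $s$ conjunctions of literals. A basic question in property testing is whether such functions can be recognized with far fewer queries than it takes to learn them. The \emph{distribution-free} model, defined by Goldreich, Goldwasser and Ron \cite{GGR98} and developed by Halevy and Kushilevitz \cite{HK07}, poses this question in the setting of PAC learning with membership queries. The tester may query an arbitrary function $f:\zo^n\to\zo$ and draw samples from an unknown distribution $\calD$. It must accept if $f$ is an $s$-term DNF, and reject if every $s$-term DNF disagrees with $f$ with probability at least $\eps$ under $\calD$.

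There are at most $4^{sn}$ formulas, so it suffices to draw $O(sn/\eps)$ labeled samples and check whether some formula fits them all. We ask when one can do better, and in particular whether the number of queries can be sublinear in $n$.

\medskip
\noindent{\bf Testing DNF under the uniform distribution.}
When $\calD$ is uniform, the answer does not depend on $n$ at all. Parnas, Ron and Samorodnitsky \cite{PRS02} proved this for monotone DNF. Diakonikolas et al.\ \cite{DLM07} proved it for general DNF by ``testing by implicit learning,'' and Bshouty \cite{Bsh20} gave a tester with $\wt O(s/\eps)$ queries. These results use the fact that long terms are almost never satisfied. Recently Chen, Pires, Pitassi and Servedio \cite{CPPS26} gave a $\poly(s/\eps)$-query tester in the \emph{relative-error} model. Long terms do matter there, but the tester is handed uniformly random satisfying assignments.

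\medskip
\noindent{\bf Distribution-free testing of basic classes.}
Juntas, and several classes contained in them, remain testable with a number of queries independent of $n$ \cite{LCSSX18,Bsh20}. Classes that may depend on all $n$ variables behave differently. Glasner and Servedio \cite{GS09} proved polynomial lower bounds for conjunctions, decision lists and halfspaces, and each of the three has since been studied closely.
\begin{itemize}
\item For conjunctions, Dolev and Ron \cite{DR11} gave an $\wt O(\sqrt n)$-query tester. Chen and Xie \cite{CX16} then showed that the complexity is $\wt\Theta(n^{1/3})$.
\item For decision lists, Chen, Fei and Patel \cite{CFP24} proved bounds of $\wt O(n^{11/12})$ and $\wt\Omega(\sqrt n)$.
\item For halfspaces, Chen and Patel \cite{CP22} showed that $\wt\Omega(n)$ queries are necessary.
\end{itemize}
DNF formulas are missing from this list. As far as we know, no $o(n)$-query distribution-free tester was known even for formulas with two terms.

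\subsection{Our Results}

Write $Q_s(n,\eps)$ for the distribution-free query complexity of testing $s$-term DNF, and $Q_\wedge(n,\eps)$ for that of testing conjunctions. Samples count as queries. Our main result is a sublinear tester.

\begin{theorem}[Testing $s$-term DNF]\label{thm:main}
For all $n$, $s$ and $\eps\in(0,1)$,
\[
Q_s(n,\eps)=\wt O\bigl(s^{10}n^{1/3}/\eps^{6}\bigr)
\qquad\text{and}\qquad
Q_s(n,\eps)=\wt O\bigl(s^{6}\sqrt n/\eps^{2}+s^8/\eps^3\bigr).
\]
\end{theorem}

No assumption is made on the lengths of the terms. Both bounds follow by plugging the testers of \cite{CX16,DR11} into a black-box reduction.

\begin{theorem}[Reduction to a single term]\label{thm:reduction}
For all $n\ge2$, $s\ge1$ and $\eps\in(0,1)$,
\[
Q_s(n,\eps)=O\left(\frac{s^5}{\eps}\,\log\frac{2s}{\eps}\cdot\log n\cdot Q_\wedge\Bigl(n,\frac{\eps}{8s}\Bigr)+\frac{s^8}{\eps^3}\log n\right).
\]
\end{theorem}

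Our lower bounds show that the exponent of $n$ is correct and that a polynomial dependence on $s$ is unavoidable.

\begin{theorem}[Lower bounds]\label{thm:lower}
There is an absolute constant $\eps_1>0$ for which the following hold.
\begin{itemize}
\item[(a)] If $1\le s\le n/2$, then $Q_s(n,\eps_1)=\wt\Omega(n^{1/3})$.
\item[(b)] For every constant $c\ge1$, if $n\le s\le n^c$, then $Q_s(n,\eps_1)=\wt\Omega(sn)$.
\end{itemize}
\end{theorem}

Fix $\eps=\eps_1$. Then the complexity is $\wt\Theta(n^{1/3})$ for $s\le\polylog(n)$, it is $n^{1/3\pm o(1)}$ for $s=n^{o(1)}$, and it is $\wt\Theta(sn)$ for $n\le s\le\poly(n)$. In particular, small DNF formulas are easier to test than decision lists.

\begin{remark}[What is left open]
Our bounds do not match when $s=n^{\alpha}$ with $0<\alpha<1$. Theorem~\ref{thm:main} improves on learning for $\alpha<1/10$. Part (b) of Theorem~\ref{thm:lower}, applied to $s$ of the variables, gives a lower bound of $\wt\Omega(s^2)$. Also, we bound only the number of queries. The last step of our tester is a search that takes time exponential in $\poly(s/\eps)$.
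\end{remark}

\subsection{Technical Overview}\label{sec:overview}

Our starting point is the work of Alman, Nadimpalli, Patel and Servedio \cite{ANPS25a} on learning DNF. They run a random walk on $f^{-1}(1)$ from an adversarially chosen positive example. The walk need not mix. They show, however, that after $(ns)^{O(\log s)}$ steps, and conditioned on an event of probability $(ns)^{-O(\log s)}$, it is nearly uniform on the satisfying assignments of one term. They call this \emph{local mixing}, and use it to produce a list that contains a term of $f$.

A tester would also like to reduce $f$ to its individual terms, since it knows how to test those. Two things prevent us from using the theorem of \cite{ANPS25a} directly. First, mixing is too expensive. If $f$ is a conjunction of a random half of the variables, then a uniform satisfying assignment carries $\Omega(n)$ bits about $f$, and each query returns one bit. Second, the term in which the walk mixes need not be satisfied by the starting example, so it may have no weight under $\calD$. We keep their plan, which is to condition on an unobservable event that confines the walk, but we change the walk.

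\subsubsection{Local Mixing with Few Steps}

The walk does not have to randomize every coordinate. It only has to move in the directions that $\calD$ cares about.

\begin{example}
Let $f=(S\wedge A)\vee(S\wedge A')$, where $S,A,A'$ are monotone conjunctions on disjoint sets of $n/2$, $n^{0.1}$ and $n^{0.1}$ variables. Start at $y=1^n$. To separate the two terms, we must flip a variable of $A$ or $A'$ without touching $S$, and random probing is unlikely to do this. But if $\calD$ often produces negative examples that satisfy $S$, then those examples point to such variables. If it does not, then $S$ is already a good substitute for both terms.
\end{example}

We therefore take our steps from negative examples. Given a negative example $z$, we use $O(s^2\log n)$ queries to find at most $s$ coordinates on which $y$ and $z$ differ and which meet every term satisfied by $y$. The danger is that flipping such a coordinate may carry the walk into a new term.

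\begin{example}
Let $f=(x_1\wedge\cdots\wedge x_{s-1}\wedge A)\vee\overline{x}_1\vee\cdots\vee\overline{x}_{s-1}$ and $y=1^n$. Flipping any of $x_1,\dots,x_{s-1}$ leaves $f$ equal to $1$, but abandons the only term that $y$ satisfies.
\end{example}

Our remedy is to make the walk very lazy. Each coordinate gets one chance to move, which it takes with probability $1/(10s)$, and it is frozen afterwards. For each term that $y$ falsifies, pick one violated coordinate and call it a \emph{guard}. With probability at least $0.9$ no guard ever moves, and then the set of satisfied terms can only shrink. Each visit to a non-guard coordinate that distinguishes two of the surviving terms has probability $1/(10s)$ of eliminating a term. So only $O(s^2)$ visits can involve such coordinates or guards, \emph{however the coordinates are chosen}. On all other unfrozen coordinates, $f$ coincides with a single term. This is our local mixing theorem (Theorem~\ref{thm:mixing}).

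\subsubsection{From Local Mixing to Testing: Sketch of Theorem~\ref{thm:reduction}}

Let $a$ be the current point and $K$ the set of frozen coordinates. The unfrozen coordinates to which $f$ is sensitive at $a$ define a conjunction, which we call the \emph{stem}. It may have $\Omega(n)$ literals, so we never write it down. Instead we use group testing to evaluate it at any desired point with $O(s^2\log n)$ queries. The evaluation either returns the correct value or raises an alarm, and an alarm supplies a coordinate on which the walk makes progress. Since Theorem~\ref{thm:mixing} allows an arbitrary choice of coordinates, we can run a conjunction tester on the stem and restart it after every alarm. After $O(s^2)$ restarts it runs to completion.

Doing this for $O(s/\eps)$ positive examples gives a list of functions, each certified to be close to a conjunction. If $f$ is an $s$-term DNF, then it is close to a disjunction of at most $s$ of them, each extended by some literals on its frozen coordinates. There are only $2^{\poly(s/\eps)}$ hypotheses of this form, so a small sample tells us whether one of them fits $f$.

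Several ingredients have earlier sources. Blum and Rudich \cite{BR95} observed that the sensitive coordinates of a point satisfying a unique term reveal all but $s$ literals of that term. The word ``stem'' is from \cite{ANPS25b}, which extends their argument, and the device of tracking one violated literal per unsatisfied term comes from the same line of work. Both papers use at least $n$ queries. The relative-error tester of \cite{CPPS26} also splits terms into a long common part and a part on few variables. Our last step is a form of testing by implicit learning \cite{DLM07}.

\subsubsection{Lower Bounds: Sketch of Theorem~\ref{thm:lower}}

Part (a) is a short reduction from testing conjunctions. For part (b), we spend half of the terms on making $f$ equal to $1$ outside a code, much as Angluin and Kharitonov \cite{AK95} do with signatures. We choose the code so that each remaining term can select $n/\polylog(n)$ random codewords and no others. Membership queries are then useless. Testing comes down to estimating the support size of $\calD$, as in \cite{BFH21,CP22}.

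\part{Local Mixing with Few Queries}

\section{Preliminaries}

For $x,y\in\zo^n$, let $x\triangle y$ be the set of coordinates on which they differ. For $I\subseteq[n]$, let $x^{\oplus I}$ be $x$ with the coordinates in $I$ flipped, and write $x^{\oplus i}$ when $I=\{i\}$. We count the constants $0$ and $1$ as conjunctions. (Under any distribution, the constant $0$ is $2^{-n}$-close to some satisfiable conjunction, so this convention affects none of the bounds.)

Whenever $f$ is an $s$-term DNF, we fix one representation of it by satisfiable terms. We write $\calT(x)$ for the set of its terms that $x$ satisfies. For a term $T$ and $K\subseteq[n]$, let $T|_K$ be the conjunction of the literals of $T$ on coordinates in $K$. We will often use the following observation:
\begin{equation}\label{eq:hit}
\text{if $T\in\calT(a)$ and $f(a^{\oplus I})=0$, then some coordinate of $I$ occurs in $T$.}
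\end{equation}

\subsection{Distribution-Free Testers}

The distance between $f$ and $g$ is $\Pr_{x\sim\calD}[f(x)\ne g(x)]$. A function is \emph{$\eps$-far} from a class if its distance to every member is at least $\eps$. A tester must accept members of the class and reject $\eps$-far functions, each with probability at least $2/3$, for every $\calD$. Repeating it $O(\log(1/\delta))$ times and taking the majority reduces the error probability to $\delta$. The notation $\wt O$ and $\wt\Omega$ hides powers of $\log(ns/\eps)$.

\begin{theorem}[Dolev and Ron \cite{DR11}; Chen and Xie \cite{CX16}]\label{thm:conj}
We have $Q_\wedge(n,\eps)=\wt O(\sqrt n/\eps)$ and $Q_\wedge(n,\eps)=\wt O(n^{1/3}/\eps^5)$. For some absolute constant $\eps_0>0$, we have $Q_\wedge(n,\eps_0)=\wt\Omega(n^{1/3})$.
\end{theorem}

\subsection{Cover-Free Families}

The following standard object goes back to Kautz and Singleton \cite{KS64}.

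\begin{lemma}\label{lem:coverfree}
There is a family $\calR$ of $O(s^2\log n)$ subsets of $[n]$ with the following property. For every $i\in[n]$ and every $P\subseteq[n]\setminus\{i\}$ with $|P|\le s$, some $R\in\calR$ contains $i$ and is disjoint from $P$.
\end{lemma}

\begin{proof}
Form a random set by including each coordinate independently with probability $1/(s+1)$. It works for a given pair $(i,P)$ with probability at least $1/(e(s+1))$. There are at most $(n+1)^{s+1}$ pairs. By a union bound, any number of independent sets exceeding $e(s+1)^2\ln(n+1)$ works for all pairs with positive probability.
\end{proof}

We fix such a family $\calR$ for the rest of the paper.

\subsection{Shrinking a Negative Example}

The next procedure moves a negative point toward a positive one, as in Bshouty's monotone theory \cite{Bsh95}. It moves by blocks, in the manner of delta debugging \cite{ZH02}. All choices are made in a fixed order, so it is deterministic.

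\algbox{
\textbf{Input:} A point $a$ with $f(a)=1$ and a set $J$ with $f(a^{\oplus J})=0$\\
\textbf{Output:} A subset of $J$ of size at most $s$

\medskip
\shrink$(a,J)$:
\begin{enumerate}
\item While $|J|>s$: split $J$ into $s+1$ blocks whose sizes differ by at most one. If some block $J'$ has $f(a^{\oplus(J\setminus J')})=0$, delete the first such block from $J$. Otherwise return $\emptyset$.
\item While some $i\in J$ has $f(a^{\oplus(J\setminus\{i\})})=0$, delete the first such $i$ from $J$.
\item Return $J$.
\end{enumerate}}

\begin{lemma}\label{lem:shrink}
For every $f$, \shrink{} makes $O(s^2\log n)$ queries. If $f$ is an $s$-term DNF, then its output $I$ is nonempty, $f(a^{\oplus I})=0$, and $f(a^{\oplus(I\setminus\{i\})})=1$ for every $i\in I$.
\end{lemma}

\begin{proof}
Each deletion in Step~1 removes at least $\lfloor|J|/(s+1)\rfloor\ge|J|/(2s+2)$ coordinates. So Step~1 has $O(s\log n)$ iterations of at most $s+1$ queries each. Step~2 makes $O(s^2)$ queries.

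Now let $f$ be an $s$-term DNF. The point $a^{\oplus J}$ is negative throughout. For each term, choose one coordinate at which this point violates it. One of the $s+1$ blocks contains no chosen coordinate, and deleting that block leaves every term violated. Hence Step~1 never returns $\emptyset$. The output is nonempty because $f(a)=1$, and the last claim is the stopping condition of Step~2.
\end{proof}

\section{Local Mixing}\label{sec:mixing}

The state of our walk is a pair $(a,K)$, consisting of a point $a\in f^{-1}(1)$ and a set $K\subseteq[n]$ of \emph{frozen} coordinates. It starts at $(y,\emptyset)$ for a given $y\in f^{-1}(1)$. It advances when a \emph{batch} of coordinates is submitted to the following procedure.

\algbox{
\textbf{Input:} A batch $I\subseteq[n]$\\
\textbf{Effect:} The state $(a,K)$ is updated

\medskip
\visit$(I)$: For each $i\in I\setminus K$, in increasing order:
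\begin{enumerate}
\item Add $i$ to $K$, and toss a coin that shows heads with probability $1/(10s)$.
\item If it shows heads and $f(a^{\oplus i})=1$, set $a\gets a^{\oplus i}$.
\end{enumerate}}

Each coordinate is flipped at most once, and $a$ always agrees with $y$ outside $K$. For the rest of this section, $f$ is an $s$-term DNF. For each term that $y$ does not satisfy, fix one coordinate at which $y$ violates it. We call these at most $s$ coordinates the \emph{guards}. They are used only in the analysis.

\begin{definition}[Settled coordinates]
In state $(a,K)$, a coordinate $i\notin K$ is \emph{settled} if it is not a guard and it occurs either in every term of $\calT(a)$ or in none of them. The other coordinates outside $K$ are \emph{unsettled}.
\end{definition}

\begin{theorem}[Local mixing]\label{thm:mixing}
Let $B=101s^2$. Suppose that the batches are chosen by any procedure, which may use its own randomness and the history of the walk. There is an event $E$ with $\Pr[E]\ge0.81$, independent of that procedure's own randomness, on which the following hold at all times.
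\begin{itemize}
\item[(i)] $\calT(a)$ is a nonempty subset of $\calT(y)$. Both $\calT(a)$ and the set of unsettled coordinates can only shrink.
\item[(ii)] For every $T\in\calT(a)$ and every set $J$ of settled coordinates, $f(a^{\oplus J})=T(a^{\oplus J})$.
\item[(iii)] At most $B$ batches contain a coordinate that is unsettled when the batch is submitted.
\end{itemize}
\end{theorem}

\begin{proof}
We draw the coins from three independent infinite streams. The first is used for guards, the second for unsettled coordinates that are not guards, and the third for settled coordinates. The choice of stream is determined by the past, so this does not change the law of the walk. Let $E$ be the event that
\begin{itemize}
\item the first $s$ coins of the first stream show tails, and
\item the first $100s^2$ coins of the second stream include at least $s$ heads.
\end{itemize}
The first condition has probability at least $0.9$. The expected waiting time for $s$ heads is $10s^2$, so the second has probability at least $0.9$ by Markov's inequality. Hence $\Pr[E]\ge0.81$. From now on assume that $E$ holds, so that no guard is ever flipped.

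A term outside $\calT(y)$ is always violated at its guard. A term of $\calT(y)$ that becomes false is violated at a frozen coordinate, and so it stays false. Thus $\calT(a)$ is a shrinking subset of $\calT(y)$, and it is nonempty because $f(a)=1$. A coordinate that occurs in all or none of the terms of a family also does so in every subfamily. So a settled coordinate stays settled until it is frozen. This proves (i).

We have just seen that every term outside $\calT(a)$ is violated by $a$ at a guard or at a frozen coordinate. If $J$ consists of settled coordinates, then $a^{\oplus J}$ still violates all of these terms. The terms of $\calT(a)$ all contain the same coordinates of $J$, so they take the same value at $a^{\oplus J}$. This proves (ii).

For (iii), we first count the visits to coordinates that are unsettled at the moment of the visit. At most $s$ of these are to guards. Consider a visit to an unsettled non-guard $i$ on which the coin shows heads. Some term of $\calT(a)$ does not contain $i$, so $f(a^{\oplus i})=1$ and the walk moves. Some other term of $\calT(a)$ does contain $i$, so $\calT(a)$ loses a term. By (i), this happens at most $s-1$ times. Hence fewer than $100s^2$ coins of the second stream are ever used, and there are at most $B$ visits to unsettled coordinates in all.

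Finally, suppose that a batch contains a coordinate $i$ that is unsettled at submission. Either $i$ is still unsettled when its turn comes, or $\calT(a)$ changed earlier in the batch. By (ii), the walk moves along a settled coordinate only if that coordinate occurs in no term of $\calT(a)$, and such a move does not change $\calT(a)$. In both cases, then, the batch includes a visit to an unsettled coordinate. This proves (iii).
\end{proof}

\part{Applications to Testing DNF}

\section{Evaluating a Stem}

For a positive point $a$, let $\Sens(a)=\{i:f(a^{\oplus i})=0\}$.

\begin{definition}[Stem]
The \emph{stem} of a state $(a,K)$ is the conjunction $C_{a,K}$ that is satisfied by $x$ if and only if $x_i=a_i$ for every $i\in\Sens(a)\setminus K$.
\end{definition}

The following deterministic procedure tries to compute the stem at a given point.

\algbox{
\textbf{Input:} A state $(a,K)$ and a point $x\in\zo^n$\\
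\textbf{Output:} A bit, or an alarm together with a batch

\medskip
\evaluate$_{a,K}(x)$:
\begin{enumerate}
\item Let $S=(a\triangle x)\setminus K$. Query $f(a^{\oplus(S\cap R)})$ for every $R\in\calR$.
\item If all the answers are $1$, return $1$.
\item Otherwise let $R$ be the first set with answer $0$, and let $I=\shrink(a,S\cap R)$.
\item If $|I|=1$, return $0$. Otherwise raise an alarm with batch $I$.
\end{enumerate}}

It makes $O(s^2\log n)$ queries. For an \emph{arbitrary} function $f$, define $g_{a,K}:\zo^n\to\zo$ by setting $g_{a,K}(x)=1$ if \evaluate$_{a,K}(x)$ returns $1$, and $g_{a,K}(x)=0$ otherwise.

\begin{lemma}\label{lem:eval}
Let $f$ be an $s$-term DNF and let $(a,K)$ be a state.
\begin{itemize}
\item[(i)] For every $T\in\calT(a)$, we have $T\le g_{a,K}\le C_{a,K}$ pointwise.
\item[(ii)] If \evaluate$_{a,K}(x)$ raises no alarm, then it returns $C_{a,K}(x)$.
\item[(iii)] On the event $E$ of Theorem~\ref{thm:mixing}, the batch of every alarm contains an unsettled coordinate.
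\end{itemize}
\end{lemma}

\begin{proof}
If $x$ and $a$ both satisfy $T$, then so does every point queried in Step~1. Hence $T\le g_{a,K}$.

Suppose that $C_{a,K}(x)=0$, so that some $i\in S$ has $f(a^{\oplus i})=0$. For each term, choose a coordinate at which $a^{\oplus i}$ violates it. Let $P$ be the set of chosen coordinates other than $i$. By Lemma~\ref{lem:coverfree}, some $R\in\calR$ contains $i$ and avoids $P$. Then $a^{\oplus(S\cap R)}$ agrees with $a^{\oplus i}$ on $P\cup\{i\}$, so it is negative and $g_{a,K}(x)=0$. This proves (i).

By (i), a returned value of $1$ is correct. If the returned value is $0$, then $I=\{i\}$ for some $i\in S\cap\Sens(a)$, and so $C_{a,K}(x)=0$. This proves (ii).

In an alarm, $I$ is disjoint from $K$, and $|I|\ge2$ by Lemma~\ref{lem:shrink}. Suppose that all of $I$ is settled, and take any $T\in\calT(a)$. By \eqref{eq:hit}, some $i\in I$ occurs in $T$. For $j\in I\setminus\{i\}$, Theorem~\ref{thm:mixing}(ii) gives $f(a^{\oplus(I\setminus\{j\})})=T(a^{\oplus(I\setminus\{j\})})=0$. This contradicts Lemma~\ref{lem:shrink}, and proves (iii).
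\end{proof}

\section{Finding a Term Implicitly}

We use the following parameters, with $B=101s^2$ as before:
\[
\gamma=\frac{\eps}{8s},\qquad
L=\Bigl\lceil\frac{50B}{\gamma}\Bigr\rceil,\qquad
m=\Bigl\lceil\frac{110s}{\eps}\Bigr\rceil,\qquad
\delta=\frac{1}{100m(B+1)}.
\]
Let $\mathcal A$ be a tester for conjunctions with distance parameter $\gamma$ and error probability $\delta$. It makes $O(Q_\wedge(n,\gamma)\log(1/\delta))$ queries.

\algbox{
\textbf{Input:} Query access to $f$, sample access to $\calD$, and a point $y\in f^{-1}(1)$\\
\textbf{Output:} A state $(a,K)$, or FAIL

\medskip
\findterm$(y)$:
\begin{enumerate}
\item Set $(a,K)\gets(y,\emptyset)$.
\item Repeat $L$ times: draw $z\sim\calD$. If $f(z)=0$, call \visit$(I(z))$, where $I(z)=\shrink(y,y\triangle z)$.
\item Make up to $B+1$ of the following attempts. Run $\mathcal A$ with fresh randomness and fresh samples from $\calD$, and supply every function value it needs by calling \evaluate$_{a,K}$.
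\begin{enumerate}
\item If an alarm is raised with batch $I$, stop $\mathcal A$, call \visit$(I)$, and go to the next attempt.
\item If $\mathcal A$ finishes without an alarm, return $(a,K)$ if it accepted and FAIL if it rejected.
\end{enumerate}
\item Return FAIL.
\end{enumerate}}

Every batch has size at most $s$, so we always have $|K|\le\kappa:=s(L+B+1)=O(s^4/\eps)$. We first give a guarantee that holds for every function.

\begin{lemma}[Returned states are close to conjunctions]\label{lem:sound}
For every $f$, the probability that \findterm{} returns a state $(a,K)$ for which $g_{a,K}$ is $\gamma$-far from conjunctions is at most $(B+1)\delta$.
\end{lemma}

\begin{proof}
The state does not change while $\mathcal A$ is running. Until an alarm is raised, the run is identical to a run of $\mathcal A$ on the fixed function $g_{a,K}$. If that function is $\gamma$-far from conjunctions, then the attempt ends in acceptance with probability at most $\delta$. Take a union bound over the attempts.
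\end{proof}

The next lemma plays the role of the list-decoding theorem of \cite{ANPS25a}. The term is recovered only implicitly and approximately,but it is one that the starting example satisfies.

\begin{lemma}[Recovering a term]\label{lem:complete}
Let $f$ be an $s$-term DNF and let $y\in f^{-1}(1)$. With probability at least $3/4$, \findterm$(y)$ returns a state $(a,K)$ such that, for some $T\in\calT(y)$, the function $\widehat T=g_{a,K}\wedge T|_K$ satisfies
\begin{equation}\label{eq:good}
\widehat T\ge T\ \text{ pointwise}
\qquad\text{and}\qquad
\Pr_{z\sim\calD}\bigl[f(z)=0\text{ and }\widehat T(z)=1\bigr]\le\gamma.
\end{equation}
\end{lemma}

\begin{proof}
Fix the three coin streams of Theorem~\ref{thm:mixing} to any outcome in $E$. The samples and the randomness of $\mathcal A$ are independent of these streams. For a state of the walk, define
\[
u=\Pr_{z\sim\calD}\bigl[f(z)=0\text{ and }I(z)\text{ contains an unsettled coordinate}\bigr].
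\]
The set $I(z)$ depends only on $y$ and $z$. So by Theorem~\ref{thm:mixing}(i), the value of $u$ never increases.

\emph{Step 2 makes $u$ small.} Let $u_t$ be its value before round $t$, and let $u_{L+1}$ be its value at the end of Step~2. Given the past, round $t$ submits a batch containing an unsettled coordinate with probability $u_t$. Theorem~\ref{thm:mixing}(iii) therefore gives
\[
L\cdot\E[u_{L+1}]\le\sum_{t=1}^L\E[u_t]\le B.
\]
By Markov's inequality, $u_{L+1}\le\gamma$ except with probability $1/50$.

\emph{Step 3 returns a state.} By Lemma~\ref{lem:eval}(iii) and Theorem~\ref{thm:mixing}(iii), there are at most $B$ alarms. So some attempt finishes without one. By Lemma~\ref{lem:eval}(ii), until an alarm is raised each attempt is identical to a run of $\mathcal A$ on the conjunction $C_{a,K}$. Hence the probability that some attempt finishes by rejecting is at most $(B+1)\delta\le1/100$.

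Altogether, with probability at least $0.81\cdot0.97>3/4$, the event $E$ holds and the algorithm returns a state $(a,K)$ with $u\le\gamma$.

\emph{Such a state satisfies \eqref{eq:good}.} Take any $T\in\calT(a)\subseteq\calT(y)$. Lemma~\ref{lem:eval}(i) gives $\widehat T\ge T$. It remains to show that $\widehat T(z)=0$ for every negative $z$ such that $I(z)$ has no unsettled coordinate. By Lemma~\ref{lem:shrink} and \eqref{eq:hit}, some $i\in I(z)$ occurs in $T$. Since $z_i\ne y_i$, the point $z$ violates $T$ at $i$. If $i\in K$, then $T|_K(z)=0$. Otherwise $i$ is settled, and Theorem~\ref{thm:mixing}(ii) gives $f(a^{\oplus i})=T(a^{\oplus i})=0$. Thus $i\in\Sens(a)\setminus K$ and $z_i\ne y_i=a_i$. It follows that $g_{a,K}(z)\le C_{a,K}(z)=0$.
\end{proof}

\section{Putting it All Together: Proof of Theorems~\ref{thm:main} and~\ref{thm:reduction}}

Let $H=(1+m3^{\kappa})^s$, and let $N=\lceil13\ln(20H)/\eps\rceil=O(s^5/\eps^2)$.

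\algbox{
\textbf{Input:} Query access to $f$, sample access to $\calD$, and parameters $s,\eps$\\
\textbf{Output:} Accept or reject

\medskip
\testdnf$(f,\calD,s,\eps)$:
\begin{enumerate}
\item For $j=1,\dots,m$: draw $y_j\sim\calD$. If $f(y_j)=1$, run \findterm$(y_j)$. If this returns a state $(a_j,K_j)$, \emph{keep} the index $j$ and write $g_j=g_{a_j,K_j}$.
\item Let $\calH$ be the set of all functions $\bigvee_{j\in J}(g_j\wedge U_j)$, where $J$ is a set of at most $s$ kept indices and each $U_j$ is a satisfiable conjunction on the coordinates $K_j$.
\item Draw $N$ fresh samples from $\calD$. At each of them, compute $f$ and every kept $g_j$.
\item Accept if and only if some $h\in\calH$ disagrees with $f$ on at most $\eps N/2$ of these samples.
\end{enumerate}}

Note that $|\calH|\le H$, and that $\calH$ is fixed before the samples of Step~3 are drawn. No state is updated in Step~3: an alarm there simply means that $g_j$ takes the value $0$. Step~4 needs no further queries.

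\paragraph{Query complexity.}
One call to \findterm{} makes
\[
O\bigl(L+B\cdot Q_\wedge(n,\gamma)\log(1/\delta)\bigr)\cdot O(s^2\log n)
\]
queries, and there are at most $m=O(s/\eps)$ calls. Step~3 makes $O(Nms^2\log n)=O(s^8\eps^{-3}\log n)$ queries. Since $L=O(s^3/\eps)$ and $\log(1/\delta)=O(\log(2s/\eps))$, the total is as stated in Theorem~\ref{thm:reduction}.

\paragraph{Soundness.}
Suppose that $f$ is $\eps$-far from $s$-term DNF. By Lemma~\ref{lem:sound}, except with probability $m(B+1)\delta=1/100$, every kept $g_j$ is within distance $\gamma$ of a conjunction. Replacing each $g_j$ by that conjunction shows that every $h\in\calH$ is within distance $s\gamma=\eps/8$ of an $s$-term DNF. So every $h\in\calH$ has distance at least $7\eps/8$ from $f$.

By a Chernoff bound, a fixed such $h$ passes Step~4 with probability at most
\[
\exp\Bigl(-\frac12\Bigl(\frac37\Bigr)^2\cdot\frac{7\eps N}{8}\Bigr)\le e^{-\eps N/13}\le\frac1{20H}.
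\]
The tester therefore accepts with probability at most $1/100+1/20$.

\paragraph{Completeness.}
Suppose that $f$ is an $s$-term DNF. For the analysis, we build a set $\calC$ of its terms, starting from the empty set. Suppose that in round $j$ of Step~1 the point $y_j$ is positive and satisfies no term of $\calC$, and that the conclusion of Lemma~\ref{lem:complete} holds. Then we add the term $T$ from that lemma to $\calC$, and record $\widehat T=g_j\wedge T|_{K_j}$. This term is new, because $y_j$ satisfies it.

Let $w_j$ be the probability under $\calD$ of the positive points that satisfy no term of $\calC$, measured just before round $j$. Let $w_{m+1}$ be its final value. The sequence $w_j$ is nonincreasing. Given the past, round $j$ adds a term with probability at least $3w_j/4$, and at most $s$ terms are ever added. Hence
\[
\frac34\,m\cdot\E[w_{m+1}]\le s.
\]
By Markov's inequality, $w_{m+1}\le\eps/8$ except with probability $32s/(3m\eps)\le1/10$.

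In that case consider $h=\bigvee_{T\in\calC}\widehat T$, which belongs to $\calH$. By \eqref{eq:good}, its false negatives have probability at most $\eps/8$, and its false positives have probability at most $s\gamma=\eps/8$. So $h$ is within distance $\eps/4$ of $f$. By a Chernoff bound, it fails Step~4 with probability at most $e^{-\eps N/12}\le1/20$. The tester therefore accepts with probability at least $0.85$.

This proves Theorem~\ref{thm:reduction}. Substituting the upper bounds of Theorem~\ref{thm:conj} gives Theorem~\ref{thm:main}. \qed

\begin{remark}[Other classes]
Negating $f$ gives the same bounds for $s$-clause CNF. They also hold for monotone $s$-term DNF. For this, take $\mathcal A$ to be a tester for monotone conjunctions, for which \cite{DR11,CX16} prove the same upper bounds, and allow only monotone $U_j$. The proof is unchanged, because by \eqref{eq:hit} every literal of a stem is a literal of a term of $f$.
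\end{remark}

\section{Lower Bounds: Proof of Theorem~\ref{thm:lower}}

We take $\eps_1=\min\{\eps_0/4,1/8\}$, where $\eps_0$ is the constant from Theorem~\ref{thm:conj}.

\subsection{Few Terms}

Part (a) follows from Theorem~\ref{thm:conj} and the next lemma.

\begin{lemma}
For $1\le s<n$, we have $Q_s(n,\eps/4)\ge Q_\wedge(n-s,\eps)$.
\end{lemma}

\begin{proof}
Given $f$ and $\calD$ on $\zo^{n-s}$, define $f'(x,v)=f(x)\wedge(v_1\vee\cdots\vee v_s)$. Let $\calD'$ draw $x\sim\calD$ and, independently, set $v=0^s$ with probability $1/2$ and $v=e_j$ with probability $1/(2s)$ for each $j\in[s]$. Each query to $f'$ or sample from $\calD'$ costs at most one query to $f$ or one sample from $\calD$. If $f$ is a conjunction, then $f'$ is an $s$-term DNF.

Suppose that $f$ is $\eps$-far from conjunctions, and let $h$ be any $s$-term DNF. Put $\sigma=\Pr_{x\sim\calD}[h(x,0^s)=1]$. The points with $v=0^s$ contribute $\sigma/2$ to the distance between $h$ and $f'$.

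Say that a term of $h$ is \emph{dedicated to $j$} if $v_j$ is the only one of $v_1,\dots,v_s$ that it contains unnegated. A term that is satisfied by $(x,e_j)$ is either dedicated to $j$ or also satisfied by $(x,0^s)$. At least $s/2$ indices $j$ have at most one dedicated term. For each such $j$, the function $h(\cdot,e_j)$ is within distance $\sigma$ of a conjunction, so its distance from $f$ is at least $\eps-\sigma$. The distance between $h$ and $f'$ is thus at least $\sigma/2+(\eps-\sigma)/4\ge\eps/4$.
\end{proof}

\subsection{Many Terms}

We use the following consequence of the support-size lower bound of Wu and Yang \cite{WY19}, which sharpens that of Valiant and Valiant \cite{VV11}. See \cite{BFH21} for its formulation as a decision problem.

\begin{theorem}[\cite{WY19}]\label{thm:support}
Let $\mu$ be an unknown distribution on $[M]$ whose nonzero probabilities are all at least $1/M$. Distinguishing $|\supp(\mu)|\le M/\log^4M$ from $|\supp(\mu)|\ge M/2$, with success probability $2/3$, requires $M/\polylog(M)$ samples.
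\end{theorem}

Fix $c$, let $n$ be sufficiently large, and let $n\le s\le n^c$. Set $M=32sn$. Let $q=\Theta(n/\log^3n)$ be a power of two, and let $d$ be a constant, depending on $c$, with $q^d\ge1000M^2$. Put
\[
k=\lceil\log_2(100sq^d)\rceil\qquad\text{and}\qquad r=dk=O(\log n).
\]
Fix distinct elements $\alpha_1,\dots,\alpha_r$ of $\mathbb F_q$.

\paragraph{The code.}
We use the Reed--Solomon construction of \cite{KS64}, together with a transcript that makes it easy to check. Consider a Boolean circuit of fan-in two whose input is a polynomial $P$ over $\mathbb F_q$ of degree less than $d$. For each $j\in[r]$ and $\beta\in\mathbb F_q$, it has an output gate $w_{j,\beta}$ that indicates whether $P(\alpha_j)=\beta$. There is such a circuit with $O(q\log^2n)=o(n)$ gates.

Let $\Enc(P)$ list the values of all its inputs and gates. We identify these with some of the $n$ variables. The other variables are ignored by all our functions and are $0$ in all samples. A string fails to be a codeword exactly when some gate has the wrong value. Using four terms per gate, the set of non-codewords is therefore described by a DNF with at most $n/2\le s/2$ terms.

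\paragraph{The instance.}
Given $\mu$ as in Theorem~\ref{thm:support}, choose independent uniform polynomials $P_1,\dots,P_M$ of degree less than $d$, and independent uniform bits $b_1,\dots,b_M$. Let $A=\{i\in\supp(\mu):b_i=1\}$. Define $f(x)=1$ for every non-codeword $x$, and
\[
f(\Enc(P))=1\iff P=P_i\text{ for some }i\in A.
\]
Let $\calD$ be the distribution of $\Enc(P_i)$ for $i\sim\mu$.

\begin{lemma}\label{lem:yes}
If $|\supp(\mu)|\le M/\log^4M$, then $f$ is an $s$-term DNF with probability at least $0.99$.
\end{lemma}

\begin{proof}
Fix the bits $b_i$. For large $n$ we have $M/\log^4M\le\lfloor s/2\rfloor\cdot q/2$. So we can split $A$ into at most $s/2$ groups of size at most $q/2$, without looking at the polynomials. For a group $\Gamma$, let $T_\Gamma$ be the conjunction of the literals $\overline{w}_{j,\beta}$ over all pairs $(j,\beta)$ such that no $i\in\Gamma$ has $P_i(\alpha_j)=\beta$. Then $\Enc(P)$ satisfies $T_\Gamma$ exactly when, at every $\alpha_j$, the polynomial $P$ agrees with some $P_i$ with $i\in\Gamma$. In particular, this holds when $P$ is one of those polynomials. It suffices to show that with probability $0.99$ it holds for no other $P$, in any group. Then $f$ is the disjunction of the terms $T_\Gamma$ and the DNF for the non-codewords.

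Fix $P$ and $\Gamma$. Suppose that $P\notin\{P_i:i\in\Gamma\}$ but $\Enc(P)$ satisfies $T_\Gamma$. For $t=1,\dots,k$, let $j_t$ be the first index at which none of $P_{i_1},\dots,P_{i_{t-1}}$ agrees with $P$, and choose $i_t\in\Gamma$ with $P_{i_t}(\alpha_{j_t})=P(\alpha_{j_t})$. The index $j_t$ exists because each earlier polynomial agrees with $P$ at fewer than $d$ points. The indices $i_t$ are distinct.

For a fixed sequence of distinct indices $i_1,\dots,i_k$, each $j_t$ is determined by the earlier polynomials. So all $k$ equalities hold with probability at most $q^{-k}$. There are at most $(q/2)^k$ sequences, so the event in question has probability at most $2^{-k}$. A union bound over $P$ and $\Gamma$ gives $sq^d2^{-k}\le1/100$.
\end{proof}

\begin{lemma}\label{lem:no}
If $|\supp(\mu)|\ge M/2$, then $f$ is $1/8$-far from $s$-term DNF with probability at least $0.99$.
\end{lemma}

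\begin{proof}
The $P_i$ are distinct except with probability $M^2/q^d\le1/1000$. Given distinct $P_i$, the values of $f$ on the support of $\calD$ are independent uniform bits. By Hoeffding's inequality, a fixed formula errs on at most $M/8$ of these points with probability at most $e^{-M/16}=e^{-2sn}$. There are at most $4^{sn}$ formulas, and each point of the support has probability at least $1/M$. The lemma follows from a union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Suppose that a tester with distance parameter $1/8$ makes $Q\le M$ queries. Given samples from $\mu$, we choose the $P_i$ and $b_i$ ourselves and simulate the tester. When it asks for a sample, we draw $i\sim\mu$ and give it $\Enc(P_i)$. We answer a query at a non-codeword with $1$. We answer a query at $\Enc(P)$ with $b_i$ if $P=P_i$ for an index $i$ that has already been drawn, and with $0$ otherwise.

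These answers agree with $f$ unless two of the $P_i$ coincide, or a query hits $\Enc(P_i)$ for an index $i$ that has not yet been drawn. In the simulation, such a $P_i$ is independent of everything that the tester has seen. So the simulation is faithful except with probability $2M^2/q^d\le1/100$.

By Lemmas~\ref{lem:yes} and~\ref{lem:no}, the tester's verdict distinguishes the two cases of Theorem~\ref{thm:support} with probability at least $2/3-0.02$. A constant number of repetitions raises this to $2/3$. Hence $Q\ge M/\polylog(M)=\wt\Omega(sn)$.
\end{proof}

\end{document}
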